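# Orbital shadowing and tolerance stability are C¹-generic exactly in dimensions one and two

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a closed connected manifold. Orbits and pseudo-orbits are two-sided unless stated otherwise. Closeness and convergence of sets refer to the Hausdorff distance between their closures.

A diffeomorphism $f$ has the *orbital shadowing property* (OSP) if for every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit is $\varepsilon$-close to an orbit. It is *tolerance stable in* $\mathrm{Diff}^r(M)$ if, for every $\varepsilon>0$ and all $g$ sufficiently $C^r$-close to $f$, each $f$-orbit is $\varepsilon$-close to a $g$-orbit and conversely. Zeeman's conjecture [T] asserts that tolerance stability is generic.

**Known results.**

- Shadowing and tolerance stability are $C^0$-generic (Pilyugin–Plamenevskaya [PP], Mazur [M]).
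- Ordinary shadowing is not $C^1$-dense (Bonatti–Díaz–Turcat [BDT]). It fails on an open dense subset of the robustly transitive, robustly non-hyperbolic diffeomorphisms (Abdenur–Díaz [AD]).
- Even OSP fails on an open subset of $\mathrm{Diff}^1(S^2\times S^1)$ (Osipov [O]).
- $C^1$-generically, pseudo-orbits are close to *finite segments* of orbits (Crovisier [C1]).

To pass from segments to full orbits one must control their infinite ends. Crovisier's *asymptotic closing problem* [C2, Question 4.12] asks first whether a given point can be put in the stable manifold of a periodic orbit by a $C^1$-small perturbation. He proposed this problem as a route to Zeeman's conjecture. On surfaces, generic OSP would follow from Smale's conjecture that hyperbolicity is $C^1$-dense. To my knowledge, all these problems were open, even on surfaces.

**New results.** We determine exactly on which manifolds Osipov's theorem holds.

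**Theorem A.** *If $\dim M\le2$, a generic $f\in\mathrm{Diff}^1(M)$ has OSP and is tolerance stable. If $\dim M\ge3$, neither property is dense in $\mathrm{Diff}^r(M)$, for any $1\le r\le\infty$.*

Call an orbit *persistent* if it is a hyperbolic periodic orbit, or a transverse homoclinic or heteroclinic orbit of hyperbolic periodic orbits.

**Theorem B.** *Let $f$ be a $C^1$-generic diffeomorphism of a closed surface.*

1. *The union of the stable manifolds of its periodic orbits is dense.*
2. *For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit is $\varepsilon$-close to a persistent orbit.*
3. *$f$ is tolerance stable in $\mathrm{Diff}^1(M)$.*

After conjugation by a diffeomorphism near the identity, (1) answers the first part of Crovisier's question on surfaces. Smale's conjecture is not assumed.

Let $\mathcal R\subset\mathrm{Diff}^1(M)$ be the open set of diffeomorphisms having two hyperbolic periodic orbits of different indices whose continuations remain in one chain class under small perturbations. Its closure contains every diffeomorphism with a heterodimensional cycle of co-index one [BD]. Such cycles can be built in a ball, so $\mathcal R\ne\emptyset$ whenever $\dim M\ge3$.

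**Theorem C.** *There is a $C^1$-open dense subset $\mathcal N\subset\mathcal R$ such that no $f\in\mathcal N$ has OSP, and no $f\in\mathcal N\cap\mathrm{Diff}^r(M)$ is tolerance stable in $\mathrm{Diff}^r(M)$, $1\le r\le\infty$.*

Theorem A follows from Theorems B and C and the openness and density of Morse–Smale circle diffeomorphisms. Theorem C concerns two-sided orbits, and makes no claim about the variant of Zeeman's conjecture for forward orbits.

The main new tool is Proposition 2. In Sections 2–5, $M$ is a surface.

## 2. Tools

We use Hayashi's connecting lemma [H] in the form of [C1, Theorem 5].

**Connecting lemma.** *Let $z$ be non-periodic for $f$ and let $\epsilon>0$. There are $N$ and arbitrarily small neighbourhoods $B'\subset B$ of $z$ with the following property. Put $\mathcal T=\bigcup_{n=0}^Nf^n(B)$ and let $f'=f$ on $\mathcal T$. Let $\sigma$ be an $f'$-orbit segment from $p\notin\mathcal T$ to $B'$, and $\tau$ one from $B'$ to $q\notin\mathcal T$. Then there is $\varphi$, supported in $\mathcal T$ and $\epsilon$-$C^1$-close to the identity, such that $f'\circ\varphi$ has an orbit segment from $p$ to $q$ contained in $\sigma\cup\tau\cup\mathcal T$.*

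We call $\mathcal T$ the *tube*. We always take the closures of $f^n(B)$, $-1\le n\le N+1$, pairwise disjoint. Then $\varphi$ preserves each $f^n(B)$.

Fix a countable base $\mathcal B$ of open sets, closed under finite unions. The next lemma is a standard consequence of the work of Pujals and Sambarino.

**Lemma 1.** *For generic $f$, every minimal set with a dominated splitting is hyperbolic.*

*Proof.* Theorem B of [PS] concerns a $C^2$ surface diffeomorphism and a compact invariant set of nonwandering points, with a dominated splitting, all of whose periodic points are hyperbolic saddles. It says that this set is $\Lambda_1\cup\Lambda_2$, where $\Lambda_1$ is hyperbolic and $\Lambda_2$ is a finite union of normally hyperbolic periodic circles carrying irrational rotations.

For $U\in\mathcal B$, let $I_g$ be the maximal $g$-invariant set in $\overline U$. The set of $g$ for which $I_g$ is dominated is open. It suffices to find an open dense subset of it on which all minimal sets in $\overline U$ are hyperbolic.

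Take a $C^2$ Kupka–Smale $g$ in this set. The nonwandering points in $I_g$ other than sinks and sources form a compact set $\Lambda_1\cup\Lambda_2$ as above, with $\Lambda_1$ of saddle type. The circles are attracting or repelling. No sink or source has its orbit near $\Lambda_1\cup\Lambda_2$, so $I_g$ contains only finitely many sinks and sources.

Remove from $\overline U$ small open trapping neighbourhoods, for $g$ or $g^{-1}$, of these sinks, sources and circles. The remaining maximal invariant set $I'$ is dominated, and all its invariant measures are carried by $\Lambda_1$. Hence $I'$ is hyperbolic.

For $g'$ near $g$, a minimal set in $\overline U$ therefore either lies near $I'$ and is hyperbolic, or lies in the continuation of a sink, source or circle. The $g'$ that are Morse–Smale on these circles form an open set accumulating on $g$. ∎

For $U,W,V_i\in\mathcal B$ define the following open sets of diffeomorphisms $g$.

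- $\mathcal O^+(U,W;V_1,\dots,V_m)$: there are a hyperbolic periodic orbit $Q\subset W\cap U$ and a forward orbit in $W^s(Q)\cap U$ meeting every $V_i$.
- $\mathcal O^-(U,W;V_1,\dots,V_m)$: the same holds for $g^{-1}$.
- $\mathcal O(U;V_1,\dots,V_m)$: some persistent orbit has closure in $U$ and meets every $V_i$.

Let $\mathcal G$ be a residual set of $f$ with these properties.

**(G1)** All periodic orbits are hyperbolic, and the conclusion of Lemma 1 holds.

**(G2)** (Crovisier [C1].) For every $\varepsilon>0$, all sufficiently fine finite pseudo-orbits are $\varepsilon$-close to finite orbit segments. Every compact invariant chain-transitive set is a limit of periodic orbits.

**(G3)** If $f$ is in the closure of one of the countably many open sets above, it belongs to that set.

## 3. Asymptotic closing without domination

**Proposition 2.** *Let $f$ be any $C^1$ surface diffeomorphism. Suppose that $\Omega=\omega(x)$ is an infinite minimal set without dominated splitting, and $x\notin\Omega$. For all neighbourhoods $\mathcal U$ of $f$ and $W$ of $\Omega$, there are $g\in\mathcal U$ and a hyperbolic periodic orbit $Q\subset W$ of $g$ with*
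$$x\in W^s_g(Q),\qquad O_g^+(x)\subset O_f^+(x)\cup W.$$

As in Pugh's closing lemma [P], we select a closest return and push in the most contracted directions. Here we must move two points at once: one closes the orbit, and the other lands in its stable manifold. Lack of domination makes this double move possible. A weight function makes the stable manifold long enough.

We may assume $x\notin W$. Fix $\eta\in(0,1/10)$ so that $f\circ\varphi\in\mathcal U$ whenever $\varphi$ is supported in sufficiently small disjoint sets on which $\|D\varphi-I\|\le4\eta$ in normal coordinates.

On $\mathbb R^2$, $\|\cdot\|$ is the Euclidean norm, $|\cdot|$ is the maximum norm, and $\square(z,r)=\{z':|z'-z|<r\}$.

### 3.1. Alternating contracted directions

**Lemma 3.** *For all $L\ge1$ and $\delta>0$ there are $y\in\Omega$, an isomorphism $\iota:\mathbb R^2\to T_yM$, times $0\le n_1<\dots<n_{3L}$, and unit vectors $\xi_k$ such that $A_k=Df^{n_k}(y)\iota$ satisfies*
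$$\|A_k\xi_k\|\,\|A_k^{-1}\|\le3.$$
*The first $L$ and last $L$ vectors are $\delta$-close to $(1,0)$, and the middle $L$ are $\delta$-close to $(0,1)$.*

*Proof.* Conformal classes of inner products on $T_yM$ form a hyperbolic plane, in which distance is the logarithm of the ratio of singular values. Seen from a base point $o$, the points of a geodesic ray have a common most contracted direction. Opposite rays give orthogonal directions.

Let $\gamma_n$, $n\ge0$, be the class of the metric pulled back by $Df^n(y)$. Consecutive distances are bounded by a constant $b$. Fix $D$ large in terms of $L,b,\delta$.

*Case 1: for some $y$, a unit ball contains $\gamma_n$ for $3L$ values of $n$.* Take $\iota$ conformal for its centre. The singular value ratios at these times are less than $3$, so any $\xi_k$ work.

*Case 2: for some $y$ and $n<m<k$, the point $\gamma_m$ is at distance at least $D$ from the geodesic segment $[\gamma_n,\gamma_k]$.* Let $q$ be the nearest point of that segment and $o$ the midpoint of $[\gamma_m,q]$. The $Lb$-neighbourhoods of $[\gamma_n,\gamma_k]$ and of $\gamma_m$ are convex and at distance at least $D/2-Lb$ from $o$. So they are seen from $o$ within arbitrarily small angles of two opposite directions. Take $\iota$ conformal for $o$, with $(1,0)$ the contracted direction of $q$. Use the three blocks of $L$ times starting at $n,m,k$, and the most contracted vectors at these times.

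If neither case occurs, then $\gamma_0,\dots,\gamma_n$ lie in the $D$-neighbourhood of $[\gamma_0,\gamma_n]$. Covering it by unit balls gives $n\le C(1+\operatorname{dist}(\gamma_0,\gamma_n))$, uniformly in $y$. Thus the singular value ratio of $Df^n$ grows uniformly exponentially on $\Omega$. By [BG, Theorem A] this is equivalent to domination, a contradiction. ∎

### 3.2. Moves

A compactly supported diffeomorphism of $\mathbb R^2$ is *horizontal* if it preserves the second coordinate, and *vertical* if it preserves the first. A *move* is a triple $(H_1,H_2,H_3)$ of smooth diffeomorphisms that are horizontal, vertical and horizontal respectively.

A compactly supported $C^1$ diffeomorphism $h'$ is *near* this move if
$$\sup\big\|D\big((H_3H_2)^{-1}h'H_1^{-1}\big)-I\big\|<\eta/10.$$
This is an open condition, satisfied by $H_3H_2H_1$. The *carrier* is the union of the supports of $h',H_1,H_2,H_3$.

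Given a finite set $\mathcal M$ of moves, a *patch* is a rescaled map $z\mapsto z_0+r\,h'((z-z_0)/r)$ with $h'$ near a move in $\mathcal M$. Its carrier is rescaled accordingly.

**Lemma 4.** *Given $\mathcal M$, there are a chart centred at a point $y\in\Omega$ and a square $V=\square(0,3a)\subset W$, relatively compact in the chart, with the following property. If $h$ is a finite product of patches with disjoint carriers in $V$, then $h\circ f$ is conjugate to an element of $\mathcal U$ by a $C^1$ diffeomorphism supported in $W$.*

*Proof.* Call $z\mapsto z+\psi(z)\xi$, with $\|D\psi\|\le\eta$, a *$\xi$-shear*. If $H$ is horizontal, then $\mathrm{id}+t(H-\mathrm{id})$, $0\le t\le1$, is a path of horizontal diffeomorphisms. Subdividing it writes $H$ as a product of $(1,0)$-shears supported in $\operatorname{supp}H$. The vertical case is the same. Choose $L$ so that $L-1$ shears suffice for each factor of each move in $\mathcal M$.

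Take $\xi_1,\dots,\xi_{3L}$ from Lemma 3. In these factorizations, replace the directions successively by the $\xi_k$, omitting $k=L,L+1,3L$. The resulting products $G_1,G_2,G_3$ tend to $H_1,H_2,H_3$ in $C^1$ as $\delta\to0$. Hence, for small $\delta$ and every $h'$ near the move,
$$c=(G_3G_2)^{-1}h'G_1^{-1}\quad\text{satisfies}\quad\|Dc-I\|<\eta/5.$$
Changing first one coordinate and then the other in the basis $(\xi_L,\xi_{L+1})$ writes $c$ as a $\xi_L$-shear followed by a $\xi_{L+1}$-shear. So $h'$ is exactly an ordered product of $\xi_k$-shears supported in its carrier. This property is preserved by rescaling and by products with disjoint carriers.

Choose a chart at $y$ whose inverse has derivative $\iota$. Put $N=n_{3L}+1$, and take $V$ so small that $V,\dots,f^N(V)$ are disjoint subsets of $W$. We have $h=S_{N-1}\cdots S_0$, where $S_{n_k}$ is a $\xi_k$-shear supported in $V$ and the other $S_n$ are the identity.

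Let $\varphi=f^nS_nf^{-n}$ on $f^n(V)$, $0\le n<N$, and the identity elsewhere. As $V$ shrinks, $D\varphi$ on $f^{n_k}(V)$ becomes uniformly close to
$$I+(A_k\xi_k)(D\psi\,A_k^{-1}),$$
which is within $3\eta$ of $I$. Thus $g=f\varphi\in\mathcal U$ for small $V$, independently of $h$.

Finally let $\Phi=f^nS_{n-1}\cdots S_0h^{-1}f^{-n}$ on $f^n(V)$, $0\le n<N$, and the identity elsewhere. Then $\Phi\circ(hf)=g\circ\Phi$. ∎

**Lemma 5.** *There are a finite set $\mathcal M$ of moves and constants $\kappa\in(0,1/10)$ and $\kappa',\epsilon>0$ such that, whenever $|p|=|v|=|w|=1$, there are diffeomorphisms of the following types.*

*(I) $h'$ is linear on $\square(0,\kappa)$, and $Dh'(0)w=\pm v/6$.*

*(II) $h'$ is affine on $\square(0,\kappa')$, $Dh'(0)w=\pm v/6$, and*
$$h'(0)=p,\qquad h'(p)=p\pm\tfrac{\kappa}{10}v.$$

*Moreover, if $c$ is supported in $\square(0,1/5)$ and $\epsilon$-$C^1$-close to the identity, then $h'c$ is near a move in $\mathcal M$. The carrier lies in $\square(0,1/5)$ for type I, and in $\square(0,0.7)\cup\square(p,0.7)$ for type II.*

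*Proof.* First fix the parameters. Three orientation-preserving linear maps, horizontal, vertical and horizontal, can send $w$ to $\pm v/6$. The first makes the first coordinate nonzero. The second sets the second coordinate to $\pm v_2/6$. The third sets the first coordinate to $\pm v_1/6$. If $v_2=0$, choose the sign so that this last step is a positive dilation.

By cutting off vector fields, each of these linear maps is the germ of a diffeomorphism of the same kind with arbitrarily small support. This gives a move whose product has type I.

For nearby parameters, compose on both sides with cut-offs of linear maps close to the identity. The result depends continuously on the parameters and remains near the same move. Compactness gives finitely many moves and uniform $\kappa,\epsilon$.

For type II put $s=\pm\kappa/10$. Let $\beta=p_1$ if $p_1\ne0$, and $\beta=1/10$ otherwise. Move two points simultaneously, linearly in each of three stages:
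$$0\to(p_1/2,0)\to(p_1/2,p_2)\to p,$$
$$p\to(\beta,p_2)\to(\beta,p_2+sv_2)\to p+sv.$$
The points never collide:

- In the first stage their heights differ, or else $|p_1|=1$ and the second point is stationary.
- In the second stage their first coordinates differ.
- In the third stage their heights differ unless $v_2=0$. In that case choose $s$ so that $sv_1$ has the sign of $\beta-p_1/2$.

Both paths stay within maximum-norm distance $1/2$ of $\{0,p\}$. Extend the velocities to horizontal or vertical vector fields, constant near the moving points and supported within distance $0.6$ of $\{0,p\}$. Insert the three linear germs above at the successive positions of the first point. This gives a move whose product has type II.

Nearby parameters are handled by cut-offs of affine maps close to the identity near $0$ and $p$. Compactness gives finitely many further moves and uniform $\kappa',\epsilon$. ∎

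Fix this $\mathcal M$, and then the chart and square $V$ of Lemma 4.

### 3.3. A weight function

By minimality there is $T$ such that every point near $\Omega$ enters $\square(0,a)$ at some time in $[1,T]$. Consider the compact set of returns
$$\mathcal E=\{(z,t):z\in\Omega\cap\overline V,\ 1\le t\le T,\ f^tz\in\overline V\}.$$
Write $\mathbf m(A)=\min_{|v|=1}|Av|$, and compute derivatives in the chart. The following is a variant of the sub-action construction of ergodic optimization.

**Lemma 6.** *There is a Lipschitz function $u:\overline V\to[0,\infty)$ with*
$$\mathbf m(Df^t(z))\,e^{u(z)}\le2e^{u(f^tz)}\qquad\text{for all }(z,t)\in\mathcal E.$$

*Proof.* Put $\alpha(z,t)=\log\mathbf m(Df^t(z))-\log2$. Call a sequence $(z_l,t_l)$ in $\mathcal E$ *exact* if $z_{l+1}=f^{t_l}z_l$. We claim that for some $k_0$, every exact sequence of length $k_0$ has $\sum\alpha<0$.

Otherwise take longer and longer exact sequences with $\sum\alpha\ge0$. Cut each where the partial sum of $\alpha+\frac12\log2$ is maximal. The lengths still tend to infinity, and all terminal sums of $\alpha+\frac12\log2$ are nonnegative. In the limit we obtain $z\in\Omega$ with infinitely many backward returns, with gaps at most $T$, such that the product of the norms of the first $l$ inverse derivatives is at most $2^{-l/2}$.

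By uniform continuity of these derivatives, $\operatorname{diam}f^{-n}(D)\to0$ for a small closed disc $D$ about $z$. Since $z$ is recurrent, $f^{-n}(D)\subset D$ for some $n\ge1$. Then $f^{-kn}z$ converges to a periodic point in $\Omega$. This contradiction proves the claim.

By compactness, for large $\lambda$ every sequence of length $k_0$ in $\mathcal E$ satisfies
$$\sum_{l\le k_0}\alpha(z_l,t_l)-\lambda\sum_{l<k_0}|f^{t_l}z_l-z_{l+1}|\le0.$$
Define
$$u(z)=\sup\sum_{l=1}^k\big(\alpha(z_l,t_l)-\lambda|f^{t_l}z_l-z_{l+1}|\big),$$
over all $k\ge0$ and all sequences in $\mathcal E$, with $z_{k+1}=z$. Splitting into blocks of length $k_0$ shows that $u$ is bounded. It is nonnegative and $\lambda$-Lipschitz. Appending $(z,t)$ gives $u(f^tz)\ge u(z)+\alpha(z,t)$. ∎

### 3.4. Proof of Proposition 2

Write $x_t=f^t(x)$. On $V$ define the Lipschitz function
$$\rho(z)=e^{u(z)}\min\{1,\operatorname{dist}(z,\partial V)/a\}.$$
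It equals $e^u$ on $\square(0,2a)$.

**The closest return.** For large $n$, choose $0\le i<j\le n$ with $x_i,x_j\in V$ minimizing
$$d=\frac{|x_i-x_j|}{\max\{\rho(x_i),\rho(x_j)\}},$$
and put $r=|x_i-x_j|$. All limits below are as $n\to\infty$, and constants do not depend on $n$.

Since $y\in\omega(x)$, we have $d\to0$. Each $x_t$ is isolated in the forward orbit, so $i\to\infty$. Since $\Omega$ has no periodic points, $j-i\to\infty$. Since $\rho$ is Lipschitz, both $d\rho(x_i)/r$ and $d\rho(x_j)/r$ tend to $1$. For large $n$, minimality of $d$ gives:

**(∗)** If $s\le n$ and $x_s\in V$, then $\square(x_s,d\rho(x_s))$ lies in $V$ and contains no other $x_t$ with $t\le n$.

Pass to a subsequence with $x_i\to z\in\Omega$. Choose $a_*\in(a,2a)$ so that the forward orbit of $z$ misses the boundary of $V_*=\square(0,a_*)$.

Let $i=t_0<t_1<\dots<t_\ell=j$, where the intermediate terms are all the times in $(i,j)$ at which $x_t\in V_*$. Call the other times in $[0,j]$ *passive*. The gaps $\tau_k=t_{k+1}-t_k$ are at most $T$, so $\ell\to\infty$.

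Put $y_k=x_{t_k}$ and $A_k=Df^{\tau_k}(y_k)$. Choose $v_k$ with $|v_k|=1$ and $|A_kv_k|=\mathbf m(A_k)$, and let $w_{k+1}=A_kv_k/|A_kv_k|$. Lemma 6 and compactness give, for large $n$,
$$|A_kv_k|\,e^{u(y_k)}\le3e^{u(y_{k+1})}.\tag{1}$$

**The perturbation.** Put $r_k=d\rho(y_k)=de^{u(y_k)}$ for $0<k<\ell$, and $r_\ell=r$. For $1\le k\le\ell$, the map
$$\zeta\mapsto y_k+A_{k-1}\big(f^{-\tau_{k-1}}(\zeta)-y_{k-1}\big)$$
fixes $y_k$ with derivative $I$. Cut it off to a map $c_k$ that agrees with it on $\square(y_k,r_k/10)$ and is supported in $\square(y_k,r_k/5)$. After rescaling by $r_k$, the maps $c_k$ tend to the identity in $C^1$, uniformly in $k$.

We use the following patches from Lemma 5, centred at $y_k$ with scale $r_k$.

- For $0<k<\ell$: $c_k$ followed by the type I map for $(w,v)=(w_k,v_k)$.
- For $k=\ell$: $c_\ell$ followed by the type II map for $p=(x_i-x_j)/r$ and $(w,v)=(w_\ell,v_0)$.

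By (∗), and since $0.2+0.7<1$, their carriers are disjoint and lie in $V$ for large $n$. Let $h$ be their product and $G=h\circ f$. Again by (∗), there is $c>0$ with
$$\operatorname{dist}(x_t,\operatorname{supp}h)\ge cr\quad\text{for every passive }t.\tag{2}$$

Let $J$ be the closed segment centred at $x_i$ with direction $v_0$ and half-length $\kappa r/10$. By construction,
$$G^i(x)=h(x_i)\in J,\qquad G^{j-i}(x_i)=h(x_j)=x_i.$$

**The segment $J$ is contracted.** Put $\theta=re^{-u(x_i)}$, so $\theta\le2d$ for large $n$. We prove by induction on $k<\ell$ that $G^{t_k-i}$ maps $J$ affinely onto a segment $J_k$ centred at $y_k$, with direction $v_k$ and half-length at most
$$2^{-k}\tfrac{\kappa}{10}\theta e^{u(y_k)}.\tag{3}$$
This holds for $k=0$. Assume it for $k$.

First we check that $f^{t-t_k}(J_k)$ misses $\operatorname{supp}h$ for $t_k<t<t_{k+1}$. This arc lies within $C2^{-k}r$ of $x_t$. So (2) proves the assertion for $k\ge k_1$, where $k_1$ is independent of $n$.

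If $k<k_1$, then $t-i\le k_1T$, and the arc is within $o(1)$ of $f^{t-i}(z)$. This point differs from $z$. It is also outside $\overline{V_*}$, because $t$ is passive and the forward orbit of $z$ misses $\partial V_*$. But $\operatorname{supp}h$ is within $o(1)$ of $\overline{V_*}\cup\{z\}$, so the assertion holds here too.

Suppose $k+1<\ell$. By (1) and (3), the segment $y_{k+1}+A_k(J_k-y_k)$ has half-length at most $0.6\kappa r_{k+1}$. The arc $f^{\tau_k}(J_k)$ is within $o(r_{k+1})$ of it, so $c_{k+1}$ maps the arc exactly onto this segment. The type I map then turns it to direction $v_{k+1}$ and divides its length by $6$. This completes the induction.

At the last step, $k+1=\ell$, the corresponding segment has length $O(2^{-\ell}r)=o(r)$. So $c_\ell$ straightens the arc, and the segment lies where the type II map is affine. Its image is a segment centred at $x_i$ with direction $v_0$ and length $o(r)$.

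Thus $G^{j-i}$ is an affine contraction of $J$ into itself. The $G$-orbit of $x$ converges to the periodic orbit of $x_i$. It agrees with the $f$-orbit before time $i$. Afterwards it stays within $O(r)$ of $\{x_i,\dots,x_j\}$, hence in $W$.

Lemma 4 transfers this picture to some $g\in\mathcal U$. If the second eigenvalue of the periodic orbit has modulus one, change it by a small perturbation, supported very near the periodic point and fixing the contracted arc pointwise. The forward orbit of $x$ meets this support only in the arc, so it is unchanged. ∎

## 4. Landing on a minimal set

Let $K$ be compact, $\Omega\subset K$ minimal, and $w\in K\setminus\Omega$. Write $w\prec_K\Omega$ if there is a sequence of orbit segments, accumulating only on $K$, whose initial points tend to $w$ and whose final points tend to $\Omega$.

The next lemma is a localized form of the asymptotic connecting argument of Crovisier [C1, Proposition 10] and Wang [W].

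**Lemma 7.** *Let all periodic orbits of $f$ be hyperbolic, and let $w\prec_K\Omega$. Let $U\supset K$ and $B_0\ni w$ be open. There is $g$ arbitrarily $C^1$-close to $f$, with $g=f$ and $Dg=Df$ on $\Omega$, and a point $x\in B_0\setminus\Omega$ with $O_g^+(x)\subset U$ and $\omega_g(x)=\Omega$.*

*Proof.* Let $W$ be a small compact neighbourhood of $\Omega$. Keep the part of each segment after its last point outside $W$. Along a subsequence, the initial points converge to some $z\in W\setminus\Omega$.

If $z$ is periodic, the segments must leave an isolating neighbourhood of its orbit. Cutting them there replaces $z$ by a non-periodic point of its unstable manifold. So we may assume $z$ is non-periodic. The remaining lengths tend to infinity because $z\notin\Omega$. Hence $O^+(z)\subset W$.

Shrink $B_0$ so that its closure misses $\Omega$. Repeating the construction, choose successively compact neighbourhoods $W_k\subset U$ shrinking to $\Omega$, points $z_k$, and connecting neighbourhoods $B_k'\subset B_k$ of $z_k$. Let $\mathcal T_k$ be their tubes, for small perturbation sizes $\epsilon_k\to0$. We can arrange that:

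- the sets $\mathcal T_k\cup f(\mathcal T_k)$ lie in $U$, accumulate only on $\Omega$, and have closures disjoint from each other, from $B_0$ and from $\Omega$;
- $W_k$ misses $\mathcal T_1,\dots,\mathcal T_{k-1}$.

Our segments supply an orbit segment $\sigma_0\subset U$ from some $x\in B_0$ to $B_1'$, and orbit segments $\sigma_k\subset W_k$ from $B_k'$ to $B_{k+1}'$.

Apply the connecting lemma successively in $\mathcal T_1,\mathcal T_2,\dots$. At step $k$, the current diffeomorphism still equals $f$ on $\mathcal T_k\cup\sigma_k$. We obtain $g_k$ with an orbit segment from $x$ to $B_{k+1}'$ inside
$$X=\bigcup_l\sigma_l\cup\bigcup_l\mathcal T_l\subset U.$$
The $g_k$ converge in $C^1$ to a diffeomorphism $g$ near $f$, with $g=f$ and $Dg=Df$ on $\Omega$. Near each point outside $\Omega$, they equal $g$ for large $k$.

The endpoints of these segments tend to $\Omega$, while $x\notin\Omega$. So their lengths tend to infinity, $O_g^+(x)\subset X$, and $x$ is not $g$-periodic.

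Each passage of this orbit through $\mathcal T_k$ ends at one of the finitely many points of $\bigcup_l\sigma_l$ in $f(\mathcal T_k)\setminus\mathcal T_k$. Hence the orbit visits each tube and each $\sigma_l$ only finitely often. Thus $\omega_g(x)\subset\Omega$, with equality by minimality. ∎

**Proposition 8.** *Let $f\in\mathcal G$ and $w\prec_K\Omega$. For all neighbourhoods $U$ of $K$, $W$ of $\Omega$ and $B$ of $w$, there are a hyperbolic periodic orbit $Q\subset W$ and a point of $B\cap W^s(Q)$ whose forward orbit lies in $U$. The same holds for $f^{-1}$.*

*Proof.* We may take $U,W,B\in\mathcal B$ and $W\subset U$. By (G3), it suffices to approximate $f$ by elements of $\mathcal O^+(U,W;B)$. Take $g$ and $x$ from Lemma 7.

If $\Omega$ is finite, then $g$ belongs to this set.

If $\Omega$ is infinite and hyperbolic, follow the orbit of $x$ until a very close late return, and then repeat that loop forever. The shadowing lemma near $\Omega$ shows again that $g$ belongs to this set.

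Otherwise $\Omega$ is infinite and, by (G1), has no dominated splitting. Apply Proposition 2 to $g$. ∎

## 5. Proof of Theorem B

Let $f\in\mathcal G$.

**Part (1).** A point $w$ of a minimal set is a limit of periodic points by (G2). For any other $w$, apply Proposition 8 with $K=M$ and a minimal set $\Omega\subset\omega(w)$.

**Part (2).** By compactness of the space of compact sets, it suffices to prove the following: if $K$ is a limit of $\delta_n$-pseudo-orbits with $\delta_n\to0$, then $K$ is a limit of persistent orbits.

The set $K$ is invariant. By (G2), it is a limit of finite orbit segments $\sigma_n$, and we may assume that it is not chain transitive.

Along a subsequence, the forward and backward limit sets of the pseudo-orbits converge to invariant subsets of $K$. Choose minimal sets $\Omega^+$ and $\Omega^-$ in these. Projecting pseudo-orbits to $K$ shows that, for each $z\in K$, there are arbitrarily fine chains in $K$ from $\Omega^-$ to $z$ and from $z$ to $\Omega^+$. Consequently
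$$K'=K\setminus(\Omega^-\cup\Omega^+)$$
is nonempty, since otherwise $\Omega^-=\Omega^+=K$.

Every $z\in K'$ satisfies $z\prec_K\Omega^+$. Indeed, fix $y\in\Omega^+$ and choose points of $\sigma_n$ tending to $z$ and to $y$. If they occur in this order infinitely often, we are done. Otherwise $y$ and $z$ lie in one chain class of $f|_K$. This class is chain transitive, and the periodic orbits given by (G2) supply the required segments. The analogous statement holds for $f^{-1}$ and $\Omega^-$.

If $z\in K'$ is periodic, these segments accumulate on a non-periodic point of its unstable manifold. So non-periodic points are dense in $K'$.

Fix $\varepsilon>0$. Choose non-periodic points $z_1,\dots,z_m\in K'$, $m\ge1$, on distinct orbits, whose orbits together with $\Omega^\pm$ are $\varepsilon$-dense in $K$. Take small neighbourhoods $U$ of $K$, $V_i$ of $z_i$, and $W^\pm\subset U$ of $\Omega^\pm$, all in $\mathcal B$. Any $f$-orbit in $U$ that meets all the $V_i$ and both $W^\pm$ is then $2\varepsilon$-close to $K$. It remains to prove
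$$f\in\mathcal O(U;V_1,\dots,V_m,W^-,W^+).\tag{4}$$

Fix an arbitrarily small perturbation size and connecting neighbourhoods $B_i'\subset B_i\subset V_i$ of $z_i$. Take them so small that their tubes, extended by one iterate at each end, lie in $U$ and have closures disjoint from each other and from $\Omega^\pm$. Shrink $W^\pm$ to miss them.

*The forward end.* For large $n$, the segment $\sigma_n$ lies in $U$ and meets every $B_i'$. Let $p$ be the preimage of its first point in $\bigcup B_i$; it lies outside the tubes. Relabel so that $B_m$ is the last of the $B_i$ to be entered for the first time.

Proposition 8 gives a forward orbit in $U$ from $B_m'$ converging to a periodic orbit $Q\subset W^+$. Use the connecting lemma at $z_m$ to join $p$ to a sufficiently late point of this orbit. The new orbit of $p$ agrees with the old one until it enters $B_m$, so it meets every $B_i$. By (G3),
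$$f\in\mathcal O^+(U,W^+;V_1,\dots,V_m).\tag{5}$$

*The backward end.* Statement (5) holds for arbitrarily small neighbourhoods of the $z_i$. So $f$ has a forward orbit $\sigma\subset U$ that meets every $B_i'$ and converges to a periodic orbit $Q\subset W^+$. Relabel so that, among its last visits to the $B_i$, the one to $B_1$ comes first.

Proposition 8 for $f^{-1}$ gives a backward orbit in $U$ from $B_1'$ converging to a periodic orbit $P\subset W^-$. Connect a sufficiently early point of it to a sufficiently late point of $\sigma$, using the tube at $z_1$. The part of $\sigma$ after its last exit from this tube is retained. We obtain a non-periodic orbit in $W^u(P)\cap W^s(Q)\cap U$ meeting all the $V_i$ and both $W^\pm$.

Both $W^u(P)$ and $W^s(Q)$ have dimension at least one. **Since $\dim M=2$**, a small change of the derivative at one point of this orbit makes the intersection transverse. Now (G3) gives (4).

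**Part (3).** For $g$ close to $f$, each $g$-orbit is a fine pseudo-orbit of $f$, hence close to an $f$-orbit by (2). Conversely, by (2) and total boundedness, finitely many persistent orbits $\varepsilon/2$-approximate all $f$-orbits. Their continuations are $\varepsilon/2$-close to them for $g$ sufficiently $C^1$-close to $f$. ∎

## 6. Proof of Theorem C

Now $M$ has any dimension. Lemma 9 is a version of Osipov's Main Lemma, and the division into two cases in Proposition 10 follows his idea [O].

**Lemma 9.** *Let $g_k\to f$ in $C^1$, and let $g_k$-orbits $O_k$ converge to $K$. If $P\subset K$ is a hyperbolic periodic orbit of $f$ with $K\cap W^s(P)=P$, then $O_k\subset W^u(P_{g_k})$ for large $k$. The same holds with stable and unstable exchanged.*

*Proof.* Fix a small compact isolating neighbourhood $N$ of $P$, and points $z_k\in O_k$ tending to $P$. Suppose infinitely many of their backward orbits leave $N$. The last points before leaving accumulate on some $z\in K$ with $O^+(z)\subset N$ and $f^{-1}z\notin\operatorname{int}N$. Then $z\in W^s(P)\setminus P$, a contradiction. ∎

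Say that $f$ is *obstructed* if there are distinct hyperbolic periodic orbits $P,Q,R$, a transitive hyperbolic set $\Lambda$ disjoint from $P\cup Q$, and an open set $U\supset P\cup\Lambda\cup Q$, such that:

**(a)** $1\le\nu:=\dim E^u(P)<\dim E^u(\Lambda)=\dim E^u(Q)$.

**(b)** The maximal invariant set in $\overline U$ has a dominated splitting $E\oplus F$, whose dominating bundle $F$ has dimension $\nu$.

**(c)** $U$ contains the orbit of a point $a\in W^u(P)$ with $\omega(a)\subset\Lambda$, and the orbit of a transverse intersection point $b$ of $W^u(\Lambda)$ and $W^s(Q)$.

**(d)** Some $y\in W^u(Q)\cap W^s(R)$ lies outside the strong unstable manifold $W^{uu}(Q)$ tangent to $F$.

**Proposition 10.** *An obstructed $C^r$ diffeomorphism does not have OSP and is not tolerance stable in $\mathrm{Diff}^r(M)$.*

*Proof. Case 1: $U$ contains no orbit of $W^u(P)\cap W^s(Q)$.*

The set $\Sigma=\Lambda\cup O(b)\cup Q$ is hyperbolic. There are arbitrarily fine forward pseudo-orbits that follow $a$, pass through $\Lambda$, and then follow $O(b)$. Shadowing near $\Sigma$ gives points $a_k\to a$ in $W^s(Q)$ such that the sets $O^+(f(a_k))$ accumulate only on $O^+(f(a))\cup\Sigma$.

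Choose $\varphi_k\to\mathrm{id}$ in $C^\infty$, supported in a fixed small ball about $a$, with $\varphi_k(a)=a_k$. Then $g_k=\varphi_kf$ has a heteroclinic orbit from $P$ to $Q$. A subsequence of these orbits converges to a set $K$ with
$$P\cup Q\subset K\subset P\cup O(a)\cup\Sigma\subset U.$$
Either OSP or tolerance stability would give $f$-orbits converging to $K$. By Lemma 9 they would eventually lie in $W^u(P)\cap W^s(Q)\cap U$, a contradiction.

*Case 2: $U$ contains an orbit $\gamma\subset W^u(P)\cap W^s(Q)$.*

Take Kupka–Smale diffeomorphisms $g_k\to f$ in $C^r$. Tolerance stability would give $g_k$-orbits converging to $\overline\gamma$. By Lemma 9 these lie in $W^u(P_{g_k})\cap W^s(Q_{g_k})$. But this set is empty, because the two dimensions add up to less than $\dim M$.

Now suppose $f$ has OSP. The set
$$K=P\cup\gamma\cup Q\cup O(y)\cup R$$
is a limit of arbitrarily fine pseudo-orbits, hence of orbits $O_k$. By Lemma 9, $O_k\subset W^u(P)$ for large $k$. Choose $z_k\in O_k$ in a fixed compact fundamental domain of $W^u_{\rm loc}(P)$. Along a subsequence, $z_k\to z\in\gamma$, with $z_k\ne z$.

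The secant directions from $z$ to $z_k$ accumulate in $T_zW^u(P)$. This space is $F(z)$. Otherwise the backward iterates of some direction in $F(z)$ would approach $E^s(P)$, contradicting continuity of $F$.

Fix $q\in Q$ and an iterate $\phi$ of $f$ fixing $q$. In a chart centred at $q$, with an adapted norm, let $\mathcal C=\{\|v_E\|\le\|v_F\|\}$. On a small compact convex neighbourhood $N$ of $q$, domination gives
$$p-p'\in\mathcal C\ \Longrightarrow\ \phi(p)-\phi(p')\in\mathcal C.$$
After applying a fixed iterate of $f$, we may assume that the forward $\phi$-orbit of $z$ stays in $\operatorname{int}N$ and that $z_k-z\in\mathcal C$.

Since $O_k$ approaches $R$, the forward $\phi$-orbit of $z_k$ leaves $N$, after a time tending to infinity. Its last points before leaving accumulate on some $y'\in K\setminus\{q\}$ whose whole backward $\phi$-orbit lies in $N\cap\mathcal C$. In this cone the $F$-component is expanded at the strong rate, so $y'\in W^{uu}(Q)\setminus Q$. But $K\cap(W^u(Q)\setminus Q)=O(y)$, contradicting (d). ∎

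It remains to show that the interior of the set of obstructed diffeomorphisms is dense in $\mathcal R$. We use two known results.

**Blenders** (Bochi–Bonatti–Díaz [BBD, §§3–4], existence of flip-flop configurations). For $f$ in an open dense subset of $\mathcal R$, one chain class contains a hyperbolic periodic orbit $P$ of some unstable dimension $\nu\ge1$ and a transitive hyperbolic set $\Lambda$ of unstable dimension $\nu+1$, with these properties.

- $\Lambda$ is the maximal invariant set in a compact neighbourhood $Z$ carrying a strictly invariant cone field of dimension $\nu$.
- A compact $\nu$-disc $\Delta\subset W^u(P)\cap Z$ is tangent to this cone field.
- For every $g$ near $f$, the set $A_g$ of points of the continuation $\Delta_g$ whose forward orbits stay in $Z$ is nonempty.

**Generic homoclinic classes** [BC, ABCDW]. For generic $f$, the chain class of a periodic orbit $R$ is its homoclinic class. If this class is nontrivial, the periodic orbits homoclinically related to $R$ whose eigenvalues are real and of distinct moduli are dense in it.

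Take $f\in\mathcal R$ satisfying both statements, and a periodic orbit $R\subset\Lambda$. Its homoclinic class contains $P$, so it is larger than $\Lambda$. Choose $Q$ outside $\Lambda$, homoclinically related to $R$, with real eigenvalues of distinct moduli. Choose transverse intersection points
$$b\in W^u(R)\cap W^s(Q),\qquad y\in W^u(Q)\cap W^s(R).$$

Each of $P,\Lambda,Q$ has a dominated splitting $E\oplus F$ with $\dim F=\nu$. Along $O(b)$, the bundle $F$ extends from $R$ and the bundle $E$ extends from $Q$. A small change of the derivative at $b$ makes them transverse. Since $W^{uu}(Q)$ has positive codimension in $W^u(Q)$, another small perturbation puts $y$ outside $W^{uu}(Q)$. The blender properties persist.

At $a\in A_f$, put $F(a)=T_a\Delta$. Let $E(a)$ be the subspace of directions whose forward iterates never enter the cone field. These spaces are complementary and depend continuously on $a$. By iteration we obtain a continuous invariant splitting on the compact set
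$$K_0=P\cup\bigcup_{n\in\mathbb Z}f^n(A_f)\cup\Lambda\cup O(b)\cup Q.$$
It is dominated over $P\cup\Lambda\cup Q$, which carries all invariant measures of $K_0$. Hence it is dominated over $K_0$.

Let $U$ be a small neighbourhood of $K_0$. Conditions (a) and (b) hold for all nearby $g$. So does (c), because $b$ persists, $A_g\ne\emptyset$, and the orbits of points of $A_g$ stay near $K_0$. Condition (d) persists by transversality at $y$ and continuity of the local unstable and strong unstable manifolds.

Thus every $g$ near the perturbed $f$ is obstructed. Let $\mathcal N$ be the intersection of $\mathcal R$ with the interior of the set of obstructed diffeomorphisms. It is open and dense in $\mathcal R$, and Proposition 10 proves Theorem C. ∎
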